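# Tame deformations of automorphic Galois representations and the Bloch–Kato conjectures

Claude

*Autonomous unpublished manuscript*

**Résumé :** On déforme une représentation galoisienne automorphe symplectique en la ramifiant modérément en une place. Pour presque tous les relèvements obtenus, les groupes de Selmer de toute construction tensorielle donnée sont aussi petits que le prévoient les conjectures de Bloch–Kato et de Jannsen.

**Abstract:** We deform a symplectic automorphic Galois representation by allowing tame ramification at one place. For almost all of the resulting lifts, the Selmer groups of any given tensor construction are as small as the conjectures of Bloch–Kato and Jannsen predict.

## 1. Introduction

### 1.1. Statement of the main theorem

Let $F$ be a totally real field and $L$ a finite extension of $\mathbb Q_p$. Let $W$ be an absolutely irreducible geometric representation of $G_F$ over $L$, of dimension $>1$ and pure of weight $w$. Put $W'=W^*(1)$. Global duality gives ([FP, II.2.2.2])

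$$\dim H^1_f(F,W)-\dim H^1_f(F,W')=\chi(W):=\sum_{v\mid p}\dim_L D_{dR,v}(W)/\mathrm{Fil}^0-\sum_{v\mid\infty}\dim W^{G_v}.\tag{1}$$

So $\dim H^1_f(F,W)\ge\max(0,\chi(W))$. For $w\neq-1$, the conjectures of Bloch and Kato [BK] predict equality. For $w=-1$, they predict that the dimension is a central order of vanishing.

Call $W$ *symplectic* if it has a perfect alternating pairing to $L(1)$. The sign of the functional equation should then be able to force a Selmer class to exist. Bellaïche and Chenevier [BC] constructed this class for Hecke characters, by deforming a non-tempered form on $\mathrm U(3)$. We study the complementary expectation: for most $W$, the only classes are those forced by (1) or by the sign.

**Definition.** We say that $W$ is *minimal* if the following hold.

* **(a)** If $W$ is not symplectic, then $\dim H^1_f(F,W)=\max(0,\chi(W))$. If $W$ is symplectic, then $\dim H^1_f(F,W)\le1$.
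* **(b)** If $w\le-1$, no nonzero class of $H^1(F,W)$ is locally trivial everywhere.

Condition (b) amounts to the vanishing of $H^2$ with restricted ramification for $W'$. For $w\le -2$ this is a case of Jannsen's conjecture [Ja]. For Artin twists of $\mathbb Q_p(1)$ it is Leopoldt's conjecture.

Fix $\rho_0:G_F\to \mathrm{GSp}_{2n}(\mathcal O_L)$ whose multiplier is the cyclotomic character $\omega$, and let $\bar\rho$ be its reduction. Assume:

* $\rho_0$ is *automorphic*, that is, $\rho_0(-n)$ is attached to a regular algebraic cuspidal representation of $\mathrm{GL}_{2n}(\mathbb A_F)$;
* $\rho_0$ is potentially crystalline above $p$;
* $p>4n+2$, and $\bar\rho(G_F)$ contains $\mathrm{Sp}_{2n}(\mathbb F_p)$.

Let $S$ be a finite set of finite places, containing those above $p$ and those where $\rho_0$ ramifies. We consider lifts of $\bar\rho$ to $\mathrm{GSp}_{2n}(\overline{\mathbb Z}_p)$ with multiplier $\omega$ which lie, at each $v\in S$, on the same local component as $\rho_0$ (see §3.1). Those unramified outside $S$ are the *base lifts*. There are finitely many.

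Fix $\alpha\in\mathbb F_p^\times\smallsetminus\{\pm1\}$. Let $\mathcal P$ be the set of primes $q\notin S$ such that $N(q):=v_p(\mathbf Nq-1)\geq 1$ and $\bar\rho(\mathrm{Frob}_q)$ has $2n$ distinct eigenvalues, one of them $\alpha$. The subset $\mathcal P_N$ where $N(q)\ge N$ has positive density.

For $1\le j\le N(q)$, let $\mathcal L(q,j)$ be the set of lifts unramified outside $S\cup\{q\}$ such that $\rho(I_q)$ has order $p^j$ and acts nontrivially only on the two eigenlines lifting $\alpha^{\pm1}$.

An *admissible pair* $(M,\xi)$ consists of:

* an irreducible algebraic representation $\xi$ of $\mathrm{GSp}_{2n}$ of dimension $>1$;
* an absolutely irreducible representation $M$ of $G_F$, unramified outside $S$, de Rham above $p$ and pure at every finite place, such that $\rho(\ker M)$ is non-central for every base lift $\rho$.

The last condition holds for every Artin representation $M$, and more generally when $M$ has virtually solvable image. Tate twists are included, since $\xi$ may be twisted by the multiplier.

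**Theorem 1.1.**

1. *Each $\mathcal L(q,j)$ is non-empty and consists of automorphic representations. It is a union of a bounded number of orbits of $\mathrm{Gal}(\overline L/L)$.*
2. *Fix finitely many admissible pairs, and let $\delta>0$. There are a constant $C$ and a set $\mathcal E\subset\mathcal P$, of relative density $<\delta$ in $\mathcal P_N$ for all $N\ge C$, with the following property. For each $q\in\mathcal P\smallsetminus\mathcal E$ and all but at most $C$ values of $j$, the representation $M\otimes\xi(\rho)$ is minimal for every $\rho\in\mathcal L(q,j)$ and every given pair $(M,\xi)$.*

Thus, if lifts are counted up to conjugacy over $L$, the proportion of minimal ones among those with $q\in\mathcal P_N$ and $j\le N$ tends to $1$ with $N$.

**Corollary 1.2.** *There is a sequence of distinct automorphic lifts $\rho_i$ of $\bar\rho$, of the same weight as $\rho_0$, such that for every irreducible Artin representation $M$ and every $\xi$ as above, $M\otimes\xi(\rho_i)$ is minimal for all large $i$. Each of the following also holds for all large $i$:*

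1. *for a given finite extension $K/F$, the group $H^2$ with restricted ramification of $\mathrm{ad}^0\rho_i$ over $K$ vanishes, where $\mathrm{ad}^0=\mathfrak{sp}_{2n}$;*
2. *a given $M\otimes\xi(\rho_i)$ satisfies the cyclotomic weak Leopoldt conjecture;*
3. *every ordinary symplectic family through $\rho_i$ has generic Selmer rank at most $1$.*

**Corollary 1.3.** *Let $K/\mathbb Q$ be a finite Galois extension. There are infinitely many non-CM newforms $f$ of weight $2$ and trivial character, with Hecke field $E_f$ and abelian variety $A_f$, such that $A_f(K)\otimes_{E_f}\overline{\mathbb Q}$ is a multiplicity-free sum of orthogonal irreducible representations of $\mathrm{Gal}(K/\mathbb Q)$.*

Upper bounds for Selmer groups have mostly come from a structure special to $W$:

* an Euler system, as in [Ka] or [LTXZZ];
* an $R=\mathbb T$ theorem when $W$ is an adjoint, as in [Al], [NT] and [AHTW];
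* the geometry of abelian varieties (see [Ge] for the recent results of OpenAI).

Work on the sign, from [BC] to [BKNO], gives lower bounds and parities. In Theorem 1.1, the Hodge–Tate weights of $M\otimes\xi(\rho)$ may have any multiplicities, and its $L$-function need not be known to continue.

### 1.2. The method

**1.2.1.** Suppose that many lifts ramified at $q$ have too many Selmer classes. Let $q$ vary so that its Frobenius tends to an element $g$. In the limit we obtain a base lift $\rho$, a first-order deformation of it, and too many Selmer classes of $M\otimes\xi(\rho)$ that extend to this deformation. This step is Taylor–Wiles patching [TW], used in characteristic zero as in [NT]. As in [BC], the conditions at $p$ must be controlled in the limit, which is done here by a theorem of Liu [Li].

**1.2.2.** The obstruction to extending a class is a bilinear form $B_g$. It is a tame height pairing in the spirit of [MT] and [Ne, ch. 11], taken in a non-abelian direction. The vanishing of the *adjoint* Selmer group lets us remove all its local terms at $S$. What remains is the explicit function (5) of $g$.

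**1.2.3.** This function factors through a Heisenberg extension. Translating $g$ by the centre changes $B_g$ by an essentially arbitrary form. Hence $B_g$ has maximal rank for almost all $g$, and Chebotarev's theorem concludes.

Shrinking a Selmer group by auxiliary primes is an established idea; see [BD], [MR] and [Zh]. Governing a pairing by a nilpotent extension goes back to Rédei and is central in [Sm]. The statement resembles Rohrlich's theorem [Ro] and the horizontal non-vanishing results of [KN]. Tame families also appear in [HPWW]. To my knowledge the new points are formula (5) and its use for all tensor constructions, including those which twisting $\rho$ by a character does not change.

### 1.3. Generalizations

The theorem falls short of the Bloch–Kato conjectures for an individual representation. It does not locate the exceptional $j$, and it says nothing about $L$-values. In the symplectic case it does not decide between dimensions $0$ and $1$. It does show that a class forced by the sign, as in [BC, Conjecture 1.1], spans the Selmer group for almost all lifts.

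Automorphic forms enter only through §3. One may therefore expect the argument to apply to other groups, such as $\mathrm U(n)$. This is not carried out here.

### 1.4. Plan of the article

Part 2 fixes notation, and part 3 recalls what we need about automorphic lifts. Part 4 constructs $B_g$, and part 5 proves that it is generically non-degenerate. Part 6 carries out the limit argument. Part 7 proves the theorem and its corollaries.

## 2. Notation and conventions

### 2.1. Galois groups and cochains

Let $\mathcal O=\mathcal O_L$, with uniformizer $\varpi$ and residue field $\mathbb F$. We enlarge $L$ when convenient.

Let $G_S$ be the Galois group of the maximal extension of $F$ unramified outside $S$ and $\infty$. Let $G^\infty\subset G_S$ be the kernel of $\omega$. We write $G_v\supset I_v$ for the local Galois and inertia groups, and put $\mathfrak g=\mathfrak{sp}_{2n}(L)$.

Cochains are continuous. For $1$-cochains,
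$$du(x,y)=xu(y)-u(xy)+u(x),\qquad (u\cup u')(x,y)=u(x)\otimes xu'(y).$$
The symbol $\eta$ always satisfies $\eta^2=0$.

### 2.2. Purity

"Pure at $v$" refers to the Weil–Deligne representation with its monodromy filtration. Purity is stable under tensor constructions.

If $V$ is pure of negative weight at $v$, then $H^0(F_v,V)=0$. If moreover $v\mid p$, then $D_{cris}(V)^{\varphi=1}=0$.

For $v\nmid p$ put $H^1_g(F_v,V)=H^1(F_v,V)$. Let $V$ be a successive extension of pure representations of weight $\ge-1$, de Rham if $v\mid p$. Applying the previous remark to $V^*(1)$ gives ([BK, §3])

$$H^1_g(F_v,V)=H^1_f(F_v,V),\qquad \dim H^1_g(F_v,V)=\dim H^0(F_v,V)+\dim D_{dR}(V)/\mathrm{Fil}^0.\tag{2}$$

The last term is omitted if $v\nmid p$.

### 2.3. Limits of semistable representations

We use the main theorem of [Li]. Let $K/\mathbb Q_p$ be finite, let $J$ be a bounded interval, and let $U$ be a representation of $G_K$ on a finite free $\mathbb Z_p$-module. Suppose that each $U/p^k$ is a subquotient of a lattice in a semistable representation with Hodge–Tate weights in $J$. Then $U[1/p]$ is semistable.

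## 3. Reminders on automorphic lifts

### 3.1. The base lifts

Automorphic representations are pure of weight $-1$ at every finite place ([BLGGT, Theorem 2.1.1], [Ca]).

For $v\in S$, consider the ring of $\mathrm{GSp}_{2n}$-valued lifts of $\bar\rho|_{G_v}$ with multiplier $\omega$. If $v\mid p$, pass to its potentially crystalline quotient with the Hodge and inertial types of $\rho_0$. By purity, $\rho_0$ is a smooth point of the generic fibre [BG]. Let $R_v$ be the reduced $\mathcal O$-flat quotient defined by the component through this point.

Let $R$ be the universal deformation ring of $\bar\rho$ on $G_S$ with these local conditions. Its $\overline{\mathbb Z}_p$-points are the base lifts.

If $v\nmid p$ and $\rho_0$ is unramified at $v$, then $R_v$ classifies unramified lifts. So enlarging $S$ only removes finitely many primes from $\mathcal P$.

We use three known results. They apply because $p\geq 2(2n+1)$ and $\bar\rho$ stays absolutely irreducible over every solvable extension, the group $\mathrm{Sp}_{2n}(\mathbb F_p)$ being perfect.

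* **[BLGGT, Theorems 2.3.1 and 2.3.2].** Work over a CM field not containing $\zeta_p$. A polarized lift which lies at every finite place on the same component as a given potentially crystalline automorphic lift is automorphic. The corresponding polarized deformation ring, with ramification allowed only at split places, is finite over $\mathcal O$.
* **[Al, Theorem B].** For an automorphic lift unramified outside $S$,
$$\ker\Big(H^1(G_S,\mathfrak g)\to\bigoplus_{v\in S}H^1(F_v,\mathfrak g)/H^1_g(F_v,\mathfrak g)\Big)=0.\tag{3}$$
* **[BG, Theorem B and §4.2].** Suppose that $\bar\rho$ is odd and $H^0(F,\mathfrak{sp}_{2n}(\mathbb F)^*(1))=0$. Then a global deformation ring with fixed multiplier, prescribed local components and regular Hodge types has dimension at least $1$.

**Proposition 3.1.** *The ring $R$ is finite over $\mathcal O$, every base lift is automorphic, and $R[1/p]$ is a product of fields.*

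*Proof:* We argue as in [PT, §3]. Choose a CM quadratic extension $E/F$, split above $S$ and not contained in $F(\zeta_p)$. Restriction to $E$ gives a map from a polarized deformation ring as above to $R$. It is surjective, because
$$H^1(G_S,\mathfrak{sp}_{2n}(\mathbb F))\to H^1(G_E,\mathfrak{gl}_{2n}(\mathbb F))$$
is injective. Hence $R$ is finite over $\mathcal O$.

The base lifts are automorphic over $E$, and so over $F$ by solvable descent [BLGGT, Lemma 2.2.2]. By (3), the tangent spaces of the Artinian ring $R[1/p]$ vanish. $\square$

Enlarge $L$ so that all base lifts are defined over $\mathcal O$, and so that $\mathbb F$ contains the eigenvalues of all elements of $\bar\rho(G_F)$.

### 3.2. Adding one prime

Let $q\in\mathcal P$. By the usual lemma on Taylor–Wiles primes, every lift of $\bar\rho|_{G_q}$ is a direct sum of characters.

Let $R_q$ be the deformation ring on $G_{S\cup q}$ with the conditions $R_v$ at $S$, and with the condition that only the characters lifting $\alpha^{\pm1}$ may ramify at $q$. Let $\lambda$ be the cocharacter of $\mathrm{Sp}_{2n}$ over $R_q$ with weights $\pm1$ on the lines lifting $\alpha^{\pm1}$ and weight $0$ on the others.

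Choose $\tau\in I_q$ generating the maximal pro-$p$ quotient of $I_q$. The universal representation $\rho_q$ satisfies $\rho_q(\tau)=\lambda(1+T)$ for an element $T\in R_q$. This makes $R_q$ an algebra over $\Lambda=\mathcal O[[T]]$, with $R_q/T=R$. By Nakayama's lemma, $R_q$ is generated over $\Lambda$ by a number of elements independent of $q$.

We fix a universal lift over $R$, and choose each $\rho_q$ so that it reduces to this lift modulo $T$.

*Proof of Theorem 1.1 (1):* Let $\zeta$ have order $p^j$, with $j\le N(q)$. The condition $1+T=\zeta$ defines a component of the local lifting ring at $q$.

The representation $\bar\rho$ is odd, since its multiplier is $\bar\omega$. The module $\mathfrak{sp}_{2n}(\mathbb F)$ is absolutely irreducible. So by [BG], the finite $\mathcal O$-algebra $R_q\otimes_\Lambda\mathcal O[\zeta]$ has a $\overline{\mathbb Z}_p$-point. The number of orbits is bounded because the number of generators of $R_q$ is.

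Choose a totally real cyclic $p$-extension $F_1/F$ over which the given lift becomes unramified above $q$. The lift is automorphic over $EF_1$, and hence over $F$. $\square$

### 3.3. Images

Let $(M,\xi)$ be an admissible pair. Let $\rho$ be a base lift or an element of some $\mathcal L(q,j)$, and put $W=M\otimes\xi(\rho)$. Let
$$H=\ker M\cap\ker\omega,\qquad \mathcal K=\ker M\cap\ker\rho\subset H.$$

**Lemma 3.2.**

1. *The group $\rho(H)$ is Zariski dense in $\mathrm{Sp}_{2n}$, and $W$ is absolutely irreducible.*
2. *Neither $\chi(W)$ nor the property of being symplectic depends on $\rho$.*
3. *Restriction to $\mathcal K$ is injective on $H^1(F,W)$ and on $H^1(F,W')$.*

*Proof:* The projective image of $\rho$ is infinite, since its Hodge–Tate weights are distinct. The Lie algebra of its Zariski closure is therefore a nonzero subrepresentation of the irreducible representation $\mathfrak g$. So the projective image is dense in $\mathrm{PGSp}_{2n}$.

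The normal subgroup $\rho(\ker M)$ is not central. For base lifts this is assumed, and for the other lifts it contains $\rho(I_q)$. Its projective image is therefore dense too. Taking commutators shows that $\rho(H)$ is dense in $\mathrm{Sp}_{2n}$. Hence $\xi(\rho)|_H$ is absolutely irreducible, and so is $W$.

Let the scalars act on $\xi$ by $z\mapsto z^d$. Then $\xi(\rho)$ has a $(-1)^d$-symmetric pairing to $L(d)$. Restricting to $H$ shows that $W$ is symplectic if and only if $M$ has a perfect $(-1)^{d+1}$-symmetric pairing to $L(1-d)$. The integer $\chi(W)$ depends on $\rho$ only through its Hodge types and the conjugacy classes of complex conjugations, and these are fixed. This proves (2).

The $p$-adic Lie algebra of $H/\mathcal K\simeq\rho(H)$ spans $\mathfrak g$ over $L$. Its radical spans a solvable ideal of $\mathfrak g$, so it is semisimple. By Lazard's theorem [La] and Whitehead's lemma, $H^1(H/\mathcal K,W)=0$. As $W^H=0$, inflation–restriction gives $H^1(G_F/\mathcal K,W)=0$. The same argument applies to $W'$. $\square$

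## 4. A tame pairing

### 4.1. Notation

In parts 4 to 6 we fix an admissible pair and treat two cases together.

* **Case (a):** $w\ge-1$, and $\mathrm{Sel}(W)=H^1_f(F,W)$. Put $h=1$ if $W$ is symplectic, and $h=\max(0,\chi(W))$ otherwise.
* **Case (b):** $w\le-1$, and $\mathrm{Sel}(W)$ is the group of everywhere locally trivial classes. Put $h=0$.

Call a lift $\rho$ *bad* if $\dim\mathrm{Sel}(M\otimes\xi(\rho))>h$.

In parts 4 and 5, $\rho$ is a fixed base lift, and $H$ and $\mathcal K$ are viewed inside $G_S$.

For $v\in S$, define $Z_v(V)\subset Z^1(G_v,V)$ as follows. In case (a) it is the space of cocycles with class in $H^1_g$. In case (b) it is the space of coboundaries. Let $Z\subset Z^1(G_S,W)$ be the space of cocycles lying in $Z_v(W)$ for all $v\in S$. By (2), these are the cocycles representing $\mathrm{Sel}(W)$.

Let $Z'\subset Z^1(G_S,W')$ be defined by the orthogonal local conditions. So $Z'$ represents $H^1_f(F,W')$ in case (a), and $H^1(G_S,W')$ in case (b).

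Choose complements $\Sigma\subset Z$ and $\Sigma'\subset Z'$ to the coboundaries, of dimensions $r$ and $r'$. If $W\simeq W'$, fix an isomorphism and choose $\Sigma\subset\Sigma'$. Global duality and §2.2 give

$$r-r'=\chi(W)\ \text{ in case (a)},\qquad r'-r=\sum_{v\mid\infty}\dim W^{G_v}\ \text{ in case (b)}.\tag{4}$$

The Lie algebra $\mathfrak g$ acts on $W$ through $\xi$. Define an equivariant map
$$\mu:W\otimes W'\to\mathfrak g^*(1),\qquad \langle Y,\mu(x,x')\rangle=\langle Yx,x'\rangle.$$

### 4.2. Local deformations

Let $\mathcal A_v\subset Z^1(G_v,\mathfrak g)$ be the space of cocycles with class in $H^1_g$. For $a\in\mathcal A_v$, put
$$W_a=M\otimes\xi\big((1+\eta a)\rho\big).$$
This is a self-extension of $W$, and it is de Rham if $v\mid p$. A cochain $b+\eta b'$ with values in $W_a$ is a cocycle if and only if $db=0$ and $db'=-a\cup b$.

**Lemma 4.1.** *The sequence*
$$0\to\eta Z_v(W)\to Z_v(W_a)\to Z_v(W)\to0$$
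*is exact. For fixed $b\in Z_v(W)$, the pairs $(a,b')$ with $a\in\mathcal A_v$ and $b+\eta b'\in Z_v(W_a)$ form a vector space. This space contains $(dY,-Yb)$ for every $Y\in\mathfrak g$.*

*Proof:* In case (b), we have $b=dx$ for a unique $x$, because $H^0(F_v,W)=0$. The pairs are then the $(a,\,a\cup x+dx')$, and the first two assertions follow.

In case (a), a subrepresentation of a de Rham representation is de Rham. So the sequence
$$0\to H^0(W)\to H^0(W_a)\to H^0(W)\to H^1_g(W)\to H^1_g(W_a)\to H^1_g(W)$$
is exact. By the dimension formula (2), its last map is onto. This gives the first assertion.

Let $U_b$ be the extension of $L$ by $W$ defined by $b$. The cocycle $b+\eta b'$ defines an extension of $U_b$ by $\eta W$ which depends linearly on $(a,b')$. Linear combinations of de Rham extensions are de Rham, which gives the second assertion.

In both cases, the pair $(dY,-Yb)$ is obtained from $(0,0)$ by conjugating by $1-\eta Y$. $\square$

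### 4.3. Removing the local terms

**Proposition 4.2.** *There are cochains $m_{b,c}\in C^1(G_S,\mathfrak g^*(1))$, bilinear in $(b,c)\in\Sigma\times\Sigma'$, with $dm_{b,c}=\mu(b\cup c)$ and the following property. For all $a_v\in\mathcal A_v$ and all $b'_v$ with $b+\eta b'_v\in Z_v(W_{a_v})$,*
$$\sum_{v\in S}\mathrm{inv}_v\big(b'_v\cup c-a_v\cup m_{b,c}\big)=0.$$

*Proof:* An element $Y\in H^0(F_v,\mathfrak g)$ is a $G_v$-endomorphism of $W$, so it preserves $Z_v(W)$. Hence $\mathrm{inv}_v(Yb\cup c)=0$. By local duality, $\mu(b\cup c)$ is trivial at every $v\in S$.

The locally trivial classes in $H^2(G_S,\mathfrak g^*(1))$ are dual to those in $H^1(G_S,\mathfrak g)$, and the latter vanish by (3). So $\mu(b\cup c)=dm$ for some $m$.

The cochain $z_v=b'_v\cup c-a_v\cup m$ is a cocycle, because
$$dz_v=-a_v\cup b\cup c+a_v\cup dm=0.$$
By Lemma 4.1 and the orthogonality of $c$ to $Z_v(W)$, its invariant is independent of $b'_v$ and linear in $a_v$. For $(a_v,b'_v)=(dY,-Yb)$ we get $z_v=-d(Y\cup m)$. So $\sum_v\mathrm{inv}_v z_v$ is a linear form on $\bigoplus_{v\in S}H^1_g(F_v,\mathfrak g)$.

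By (3) and Poitou–Tate duality, every such form is given by pairing with a class in $H^1(G_S,\mathfrak g^*(1))$. Adding a cocycle to $m$, we can make the form zero.

Do this for $b$ and $c$ in bases of $\Sigma$ and $\Sigma'$, and extend bilinearly. For fixed $(a_v)$ the sum is bilinear in $(b,c)$, so it vanishes identically. $\square$

### 4.4. Definition of the pairing

Let $\Omega\subset G^\infty$ be the set of $g$ such that $\bar\rho(g)$ has distinct eigenvalues, one of them $\alpha$. It is open, closed and non-empty.

For $g\in\Omega$, let $t_g\in\mathfrak g$ act by $\pm1$ on the eigenlines of $\rho(g)$ lifting $\alpha^{\pm1}$, and by $0$ on the others. It depends continuously on $g$. It acts on $W$ as a nonzero semisimple operator commuting with $g$.

If $g-1$ is invertible on $t_gW$, define a bilinear form on $\Sigma\times\Sigma'$ by

$$B_g(b,c)=\big\langle t_g,\,m_{b,c}(g)\big\rangle-\big\langle (g-1)^{-1}t_g\,b(g),\,c(g)\big\rangle .\tag{5}$$

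Here we have fixed a basis of $L(1)$.

We say that $g$ is *generic for $\rho$* if $g-1$ is invertible on $t_gW$ and the kernel of $B_g$ in $\Sigma$ has dimension at most $h$. This is an open condition on $g\in\Omega$.

## 5. Non-degeneracy

**Proposition 5.1.** *Almost every $g\in\Omega$, for the Haar measure of $G^\infty$, is generic for $\rho$.*

### 5.1. Invertibility

Fix $g_0\in G^\infty$. On a maximal torus of $\mathrm{Sp}_{2n}$, consider the function
$$\prod_{\beta,\kappa}\big(1-\beta\kappa(x)\big).$$
Here $\beta$ runs over the eigenvalues of $M(g_0)$, and $\kappa$ over the nonzero weights of $\xi|_{\mathrm{Sp}_{2n}}$. The function is nonzero and Weyl-invariant, so it extends to a nonzero polynomial class function $P$ on $\mathrm{Sp}_{2n}$.

For $g\in Hg_0\cap\Omega$ with $P(\rho(g))\ne0$, the operator $g-1$ is invertible on $t_gW$.

Every open subgroup of the $p$-adic Lie group $\rho(H)$ is Zariski dense. So the analytic function $P$ vanishes on no open subset of $\rho(Hg_0)$, and its zero set there has measure zero. By Fubini's theorem, $B_g$ is defined for almost all $g$.

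### 5.2. Translation by commutators

Let $\mathcal C$ be the closed commutator subgroup of $\mathcal K$. The cocycles $b$ and $c$ are homomorphisms on $\mathcal K$, so they vanish on $\mathcal C$.

Write $m=m_{b,c}$. For $x\in\mathcal K$ and any $y\in G_S$,
$$m(xy)=m(x)+m(y)-\mu(b(x),c(y)).$$
Two formulas follow. For $u\in\mathcal C$,
$$B_{ug}=B_g+\Delta(u),\qquad\text{where }\ \Delta(u)(b,c)=\langle t_g,m_{b,c}(u)\rangle,$$
and $\Delta$ is a continuous homomorphism. For $x,y\in\mathcal K$,

$$\Delta([x,y])(b,c)=\langle t_gb(y),c(x)\rangle-\langle t_gb(x),c(y)\rangle.\tag{6}$$

**Lemma 5.2.** *The $L$-span of $\Delta(\mathcal C)$ contains a form whose kernel in $\Sigma$ has dimension at most $h$.*

*Proof:* Suppose first that $W\not\simeq W'$. Evaluation gives an equivariant homomorphism
$$\mathcal K\to\mathrm{Hom}(\Sigma,W)\oplus\mathrm{Hom}(\Sigma',W').$$
Its image spans the target. Otherwise, by Schur's lemma, a nonzero element of $\Sigma$ or of $\Sigma'$ would vanish on $\mathcal K$, contrary to Lemma 3.2 (3).

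The right side of (6) is bilinear in the images of $x$ and $y$. So the span of $\Delta(\mathcal C)$ contains the forms $\langle t_gf(b),f'(c)\rangle$ for all linear maps $f:\Sigma\to W$ and $f':\Sigma'\to W'$. Since $t_g\neq0$ on $W$, it contains all bilinear forms. We conclude by (4).

Suppose now that $W=W'$, so that $\Sigma\subset\Sigma'$. In the same way, the image of $\mathcal K$ spans $\mathrm{Hom}(\Sigma',W)$. The pairing on $W$ is invariant under $\rho(H)$, hence under $\mathrm{Sp}_{2n}$. So $t_g$ is skew for it.

If the pairing is symmetric, the form $\langle t_g\cdot,\cdot\rangle$ is alternating and nonzero. Then (6) yields the restrictions to $\Sigma\times\Sigma'$ of all symmetric forms on $\Sigma'$. A non-degenerate one has zero kernel.

If the pairing is alternating, (6) yields the restrictions of all alternating forms on $\Sigma'$. One of these has a radical of dimension at most $1$, which settles case (a).

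In case (b), complex conjugations have multiplier $-1$ on $W$, so $W^{G_v}\ne0$ for $v\mid\infty$. Thus $r'>r$ by (4), and the radical can be chosen to meet $\Sigma$ trivially. $\square$

### 5.3. End of the proof of Proposition 5.1

Fix $g$ for which $B_g$ is defined. We may assume $r>h$.

By Lemma 5.2, some minor of size $r-h$ of $B_g+\Delta$ is a nonzero polynomial in $\Delta$ on the span of $\Delta(\mathcal C)$. Indeed, its part of top degree is nonzero.

The group $\Delta(\mathcal C)$ is a finite free $\mathbb Z_p$-module which spans this space. The minor restricts to a nonzero polynomial in its $\mathbb Z_p$-coordinates, so it vanishes only on a set of measure zero. Thus $ug$ is generic for almost all $u\in\mathcal C$. Fubini's theorem finishes the proof. $\square$

## 6. Limits of bad lifts

**Proposition 6.1.** *Let $q_i\in\mathcal P$ be such that $\mathcal L(q_i,j)$ contains a bad lift for at least $i$ values of $j$. Let $\sigma_i\in G_{q_i}$ be Frobenius elements whose images $g_i\in G_S$ converge to $g$. Then $g\in\Omega$, and $g$ fails to be generic for some base lift.*

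Since $N(q_i)\ge i$, we have $g\in\Omega$. Suppose, for a contradiction, that $g$ is generic for every base lift.

We pass to subsequences freely. Write $G_i=G_{S\cup q_i}$, and let $\tau_i\in I_{q_i}$ be as in §3.2. Put
$$e=\dim W+h+1.$$
Fix integral models of $M$ and $\xi$, and let $W^\circ$ be the free $\mathcal O$-module underlying their tensor product.

### 6.1. The modules spanned by cocycles

Choose one bad lift for each of the given values of $j$. Let $A_i$ be the image of $R_{q_i}$ in the product of their coefficient fields. These lifts define distinct primes of $R_{q_i}$, so $A_i[1/p]$ is the product of the corresponding residue fields.

The kernel of $\Lambda\to A_i$ is generated by a product of at least $i$ distinguished polynomials. It therefore lies in $\mathfrak m^i$, where $\mathfrak m=(\varpi,T)$.

Each bad lift has $e$ linearly independent cocycles with class in $\mathrm{Sel}$, coboundaries included. Together they form a cocycle
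$$\mathbf b_i\in Z^1\big(G_i,\ W^\circ\otimes_{\mathcal O}A_i[1/p]^e\big).$$
In case (b), also choose $\mathbf x_{i,v}$ with $\mathbf b_i|_{G_v}=d\mathbf x_{i,v}$ for each $v\in S$.

Let $X_i\subset A_i[1/p]^e$ be the $A_i$-module generated by the coordinates, in a basis of $W^\circ$, of the values of $\mathbf b_i$ and, in case (b), of the $\mathbf x_{i,v}$. By compactness it is finite over $A_i$.

By linear independence, $X_i[1/p]=A_i[1/p]^e$. Since $A_i$ is torsion-free, the Fitting ideal $\mathrm{Fitt}_{e-1}(X_i)$ is zero.

The number of generators of $X_i$ is bounded. Indeed, an $A_i$-linear map $X_i\to\mathbb F$ is determined by the images of $\mathbf b_i$ and of the $\mathbf x_{i,v}$. Moreover,
$$\dim Z^1(G_i,W^\circ/\varpi)\le\dim Z^1(G_S,W^\circ/\varpi)+\dim W,$$
because a cocycle vanishing at $\tau_i$ factors through $G_S$.

### 6.2. Patching

For each $k$, the data consisting of the $\Lambda$-algebra $A_i/\mathfrak m^k$, the surjection $R\to A_i/(\mathfrak m^k,T)$ and the module $X_i/\mathfrak m^k$ fall into finitely many isomorphism classes.

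A diagonal argument gives a finite $\Lambda$-algebra $A$, a surjection $R\to A/T$, a finite $A$-module $X$, and compatible isomorphisms
$$A/\mathfrak m^{i+1}\simeq A_i/\mathfrak m^{i+1},\qquad X/\mathfrak m^{i+1}\simeq X_i/\mathfrak m^{i+1}.$$
Fitting ideals commute with base change, so $\mathrm{Fitt}_{e-1}(X)=0$.

The map $\Lambda\to A$ is injective. Indeed, let $f$ be in its kernel, and let $s$ bound the number of generators of the $A_i$ over $\Lambda$. Then $fA_i\subset\mathfrak m^{i+1}A_i$. The determinant trick gives
$$f^s\in\mathfrak m^{i+1}+\ker(\Lambda\to A_i)\subset\mathfrak m^i$$
for all $i$. Hence $f=0$.

So $A$ has a quotient $D$ which is a domain containing $\Lambda$. Let $\mathfrak p$ be a prime of $D$ above $(T)$. The ring $D_{\mathfrak p}/T$ is a localization of a quotient of $R[1/p]$. By Proposition 3.1 it is the field $L$, and it defines a base lift $\rho$. Therefore $D_{\mathfrak p}$ is a discrete valuation ring with uniformizer $T$. Over this ring, $X$ has rank at least $e$.

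Reduce modulo $T^2$ and clear denominators. We obtain:

* a homomorphism $\phi:A\to\mathcal O[\eta]$ with $\phi(T)=p^\ell\eta$ for some $\ell\geq 0$;
* $\phi$-linear maps $\theta_1,\dots,\theta_e:X\to\mathcal O[\eta]$ whose reductions modulo $\eta$ are linearly independent over $\mathcal O$.

Modulo $\varpi^i$, these maps are defined on $A_i$ and $X_i$.

From now on $W=M\otimes\xi(\rho)$. Let $\theta$ be an $\mathcal O$-linear combination of $\theta_1,\dots,\theta_e$. Working modulo $\varpi^i$, write
$$\phi(\rho_{q_i})=(1+\eta a_i)\rho,\qquad \tilde b_i=\theta(\mathbf b_i)=b_i+\eta b'_i.$$
Since $\rho_{q_i}(\tau_i)=\lambda(1+T)$, we have

$$a_i(\tau_i)=p^\ell\,t_{g_i}.\tag{7}$$

The subsequences below are chosen for $\theta_1,\dots,\theta_e$ at once. So all limits depend linearly on $\theta$.

### 6.3. The place $q_i$

The cocharacter $\lambda$ splits $W^\circ\otimes X_i$ into its part of weight zero and its part of nonzero weight. Both are stable under $G_{q_i}$.

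After inverting $p$, the cocycle $\mathbf b_i$ is a coboundary on $I_{q_i}$. So $\mathbf b_i(\tau_i)$ lies in the part of nonzero weight, and the same is true of $\tilde b_i(\tau_i)$.

Consider the affine action of $G_{q_i}$ defined by $\tilde b_i$. The image of inertia is a $p$-group, generated by the image of $\tau_i$. Since $p$ is odd, this element is killed by $p^i$. As $\mathbf Nq_i\equiv1\pmod{p^i}$, it commutes with the image of $\sigma_i$. Therefore
$$(\sigma_i-1)\,\tilde b_i(\tau_i)=(\tau_i-1)\,\tilde b_i(\sigma_i)=\eta\,p^\ell\,t_{g_i}b_i(\sigma_i).$$

We may assume that the operators $\sigma_i$, the weight decompositions and the vectors in this formula converge $\varpi$-adically. The limit of $\sigma_i-1$ is invertible on the part of nonzero weight, because $g-1$ is invertible on $t_gW$. Hence
$$b_i(\tau_i)\to0,\qquad b'_i(\tau_i)\to p^\ell(g-1)^{-1}t_g\lim b_i(\sigma_i).$$

It follows that, for each $k$ and all large $i$, the cocycle $b_i$ modulo $\varpi^k$ factors through $G_S$. The set $Z^1(G_S,W^\circ/\varpi^k)$ is finite. So we may assume that there is $b\in Z^1(G_S,W^\circ)$ with $b_i\equiv b\pmod{\varpi^k}$ for each $k$ and all large $i$. Then

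$$b'_i(\tau_i)\longrightarrow p^\ell\,(g-1)^{-1}t_g\,b(g).\tag{8}$$

### 6.4. The places of $S$

The groups $G_v$ are topologically finitely generated. So we may assume that $a_i|_{G_v}$ and $b'_i|_{G_v}$ converge uniformly to cochains $a_v$ and $b'_v$. In case (b), we may also assume that $\theta(\mathbf x_{i,v})$ converges to an element $x_v+\eta x'_v$.

**Lemma 6.2.** *We have $a_v\in\mathcal A_v$ and $b+\eta b'_v\in Z_v(W_{a_v})$. In particular $b\in Z$.*

*Proof:* Let $v\mid p$. All our lifts, and $M$, are semistable over one fixed finite extension $K$ of $F_v$, with Hodge–Tate weights in a fixed interval. So $\rho_{q_i}\otimes A_i$ is a lattice in such a representation of $G_K$.

The representation $(1+\eta a_i)\rho$ is a quotient of a finite sum of copies of this lattice. By §2.3, $(1+\eta a_v)\rho$ is de Rham. Thus $a_v\in\mathcal A_v$.

In case (a), the classes chosen in §6.1 lie in $H^1_f$. So the extension of $\mathcal O$ by $W^\circ\otimes X_i$ defined by $\mathbf b_i$ is a lattice in a semistable representation of $G_K$ with bounded weights. Its push-out by $\theta$ is a quotient of the direct sum of this lattice and copies of $W^\circ\otimes A_i$. By §2.3, the extension defined by $b+\eta b'_v$ is de Rham. For $v\nmid p$, neither $\mathcal A_v$ nor case (a) imposes a condition.

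In case (b), we have $b+\eta b'_v=d(x_v+\eta x'_v)$ for all $v\in S$. $\square$

**Lemma 6.3.** *The map $\theta\mapsto b$ is injective.*

*Proof:* Suppose $b=0$. In case (b), the $x_v$ are then invariant, so they vanish by §2.2.

For each $k$ and all large $i$, the map $\theta$ modulo $(\eta,\varpi^k)$ therefore kills all the generators of $X_i$. So $\theta\equiv0\pmod\eta$. The reductions of $\theta_1,\dots,\theta_e$ are independent, so $\theta=0$. $\square$

The cocycles $b$ thus span a subspace of $Z$ of dimension $e$. Since $\Sigma$ has codimension $\dim W$ in $Z$, this subspace meets $\Sigma$ in a subspace $\Sigma_0$ of dimension at least $h+1$.

### 6.5. The reciprocity law

We show that $\Sigma_0$ lies in the kernel of $B_g$.

Let $b\in\Sigma_0$ and $c\in\Sigma'$. After scaling, we may assume that $b$ comes from some $\theta$, and that $c$ and $m=m_{b,c}$ are integral. Fix $k$. For large $i$,
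$$z=b'_i\cup c-a_i\cup m$$
is a $2$-cocycle of $G_i$ with values in $(\mathcal O/\varpi^k)(1)$.

By Lemma 6.2 and Proposition 4.2, its invariants at the places of $S$ have sum zero. Since $p$ is odd, the reciprocity law gives $\mathrm{inv}_{q_i}z=0$. So $z=df$ on $G_{q_i}$ for some cochain $f$.

The group $G_{q_i}$ acts trivially on the coefficients. The cochains $c$ and $m$ factor through $G_S$ and vanish at $1$. So $z(x,y)=0$ for $y\in I_{q_i}$, that is,
$$f(xy)=f(x)+f(y)\qquad(x\in G_{q_i},\ y\in I_{q_i}).$$
In particular $f$ is a homomorphism on inertia. It is invariant there under conjugation by $\sigma_i$, because $\mathbf Nq_i\equiv1\pmod{p^k}$. Hence
$$f(\tau_i\sigma_i)=f(\sigma_i\cdot\sigma_i^{-1}\tau_i\sigma_i)=f(\sigma_i)+f(\tau_i).$$
This says that $z(\tau_i,\sigma_i)=0$, or
$$\langle b'_i(\tau_i),c(g_i)\rangle\equiv\langle a_i(\tau_i),m(g_i)\rangle\pmod{\varpi^k}.$$

Let $i$ tend to infinity, and then $k$. By (7) and (8), we get $p^\ell B_g(b,c)=0$.

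So the kernel of $B_g$ has dimension at least $h+1$. This contradicts the genericity of $g$ and proves Proposition 6.1. $\square$

## 7. End of the proof

### 7.1. Proof of Theorem 1.1 (2)

Fix one admissible pair and one of the cases (a), (b). Let $\mathcal N\subset\Omega$ be the set of elements that are non-generic for some base lift. By Propositions 3.1 and 5.1, it is closed and has measure zero.

Choose an open and closed subset $U\subset G_S$ containing $\mathcal N$, with
$$\mathrm{vol}(U\cap\Omega)<\delta\,\mathrm{vol}(\Omega).$$
Let $\mathcal E$ be the set of $q\in\mathcal P$ all of whose Frobenius elements lie in $U$.

Take a finite quotient of $G_S$ through which $U$ and $\bar\rho$ are defined. For large $N$, the kernel of $\omega$ modulo $p^N$ has the same image in this quotient as $G^\infty$. By Chebotarev's theorem, $\mathcal E$ then has relative density $<\delta$ in $\mathcal P_N$.

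Suppose that the number of $j$ for which $\mathcal L(q,j)$ contains a bad lift is unbounded on $\mathcal P\smallsetminus\mathcal E$. By compactness we obtain a sequence as in Proposition 6.1 whose limit $g$ lies outside $U$. That proposition gives $g\in\mathcal N\subset U$, a contradiction.

Now apply this to each given pair and to its dual $(M^*(1),\xi^*)$, in every applicable case, after dividing $\delta$ by the number of cases. Let $\rho$ be a lift that is bad in none of them, and let $W=M\otimes\xi(\rho)$.

* Condition (b) holds by case (b).
* If $w\ge-1$, condition (a) follows from case (a) and the lower bound given by (1).
* If $w\le-2$, then $W'$ has weight $\ge0$ and $\chi(W')=-\chi(W)$. So (1) gives
$$\dim H^1_f(F,W)=\chi(W)+\max(0,-\chi(W))=\max(0,\chi(W)).$$

Hence $W$ is minimal. $\square$

### 7.2. Proof of Corollary 1.2

There are countably many pairs with $M$ an Artin representation. Apply Theorem 1.1 to the first $i$ of them, enlarging $S$ and $L$. Choose $q\notin\mathcal E$ with $N(q)>C$, different from the primes already used. Some $\mathcal L(q,j)$ then provides $\rho_i$.

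By duality and §2.2, condition (b) for $W$ gives $H^2(G_{S\cup q},W')=0$. Taking $\xi$ to be the adjoint representation twisted by the multiplier, Shapiro's lemma gives (1).

The same vanishing holds for $p-1$ consecutive Tate twists, of non-negative weight, of a given $M\otimes\xi(\rho_i)$ or of its dual. Each component of the second Iwasawa cohomology group then has a twist with finite coinvariants. So it is torsion, which is (2).

For (3), use the Selmer complex of the family, with Greenberg's conditions above $p$ and no conditions elsewhere. The representation $\rho_i$ is pure and potentially crystalline. So the fibre of this complex at $\rho_i$ has first cohomology $H^1_f(F,\rho_i)$ ([Ne, §9.6]), of dimension at most $1$. Semicontinuity gives the claim. $\square$

### 7.3. Proof of Corollary 1.3

Take $F=\mathbb Q$, $n=1$, $p=7$, and let $\rho_0$ be the Tate module of $X_0(11)$. Its reduction modulo $7$ is surjective. The $\rho_i$ of Corollary 1.2 come from non-CM newforms $f$ of weight $2$ and trivial character.

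Let $M$ be an irreducible representation of $\mathrm{Gal}(K/\mathbb Q)$. By Kummer theory, the multiplicity of $M^*$ in $A_f(K)\otimes_{E_f}\overline{\mathbb Q}_p$ is at most $\dim H^1_f(\mathbb Q,M\otimes\rho_i)$.

We have $\chi(M\otimes\rho_i)=0$. By the proof of Lemma 3.2, $M\otimes\rho_i$ is symplectic exactly when $M$ is orthogonal. For large $i$, minimality gives the result. $\square$
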